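\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}{\mathsf n}
\newcommand{\Deg}{\operatorname{Deg}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Generic regularity for elastic contact]{Generic regularity of the contact region\\ of an elastic body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a linearly elastic body in $\R^{n+1}$, of any smooth shape, in frictionless contact with a rigid foundation. The material may be inhomogeneous, and is isotropic or weakly anisotropic along the contact boundary.

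We prove that for a generic load, and in every dimension, there are no degenerate points: the contact region is bounded by a $C^{1,\alpha}$ hypersurface, and the pressure is positive in its interior. This is the analogue of Schaeffer's conjecture for Signorini's original problem.

The problem has no comparison principle and no known frequency formula. We replace both by a Carleman inequality for the difference of two solutions.
\end{abstract}

\maketitle

\section{Introduction}

Signorini asked for the equilibrium of an elastic body that rests on a rigid frictionless support \cite{Sig59}. The main unknown is the region where the two touch. Fichera constructed solutions \cite{Fic64}, and Kinderlehrer and Schumann studied their regularity \cite{Kin81,Sch89}. For a homogeneous isotropic body with a flat face, Andersson proved the optimal regularity of the displacement and showed that the boundary of the contact region is $C^{1,\alpha}$ near its \emph{regular} points \cite{And16}. R\"uland and Shi obtained higher regularity in that setting \cite{RS22}.

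Other, \emph{degenerate}, points do occur, for instance when two contact spots merge. One expects a small change of the data to remove them. For the classical obstacle problem this is a conjecture of Schaeffer \cite{Sch74}. It was proved by Monneau in $\R^2$ \cite{Mon03}, by Figalli, Ros-Oton and Serra up to $\R^4$ \cite{FRS20}, and by Kim in $\R^5$ \cite{Kim26}. The scalar model of Signorini's problem is the thin obstacle problem. There the result is due to Fern\'andez-Real and Ros-Oton in $\R^2$ \cite{FR21}, and to Fern\'andez-Real and Torres-Latorre in $\R^3$ and $\R^4$ \cite{FT23}; see \cite{CC24} for the fractional Laplacian. The physical question behind \cite[Conjecture 1.1]{FT23} is the following.

\begin{conj}\label{conj}
For a generic load, the contact region of an elastic body has no degenerate points.
\end{conj}

The proofs just cited use ordered families of solutions, together with monotonicity formulas that make blow-ups homogeneous. Neither tool is available in elasticity. Ordered loads do not give ordered displacements, and no analogue of Almgren's formula is known for an anisotropic material, however weak the anisotropy. To our knowledge, no case of Conjecture \ref{conj} was known for a bounded body in $\R^3$.

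Here we prove it in all dimensions, for an open set of materials that contains the isotropic ones.

\subsection{The contact problem and the free boundary}
Let $\Omega\subset\R^{n+1}$, $n\ge1$, be a bounded smooth connected domain with outer normal $\nn$. Let $\Sigma,\Sigma_D\subset\p\Omega$ be nonempty smooth open subsets with disjoint closures. An \emph{elasticity tensor} is a symmetric positive definite operator on symmetric matrices, and $\mathsf C$ denotes a smooth field of such tensors on $\overline\Omega$. Given a load $F\in C^\infty(\overline\Omega;\R^{n+1})$ and an initial gap $g\in C^\infty(\overline\Sigma)$, the displacement $U$ minimizes
\begin{equation}\label{eq:elastic}
\int_\Omega \tfrac12\,\mathsf Ce(U):e(U)-F\cdot U,\qquad e(U)=\tfrac12(\nabla U+\nabla U^T),
\end{equation}
among $H^1$ fields with $U=0$ on $\Sigma_D$ and $U\cdot\nn\le g$ on $\Sigma$. The final gap $u=g-U\cdot\nn$ and the pressure $\mu=-\nn\cdot\mathsf Ce(U)\nn$ satisfy
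\[
u\ge0,\qquad\mu\ge0,\qquad u\mu=0\qquad\text{on }\Sigma.
\]
Under our assumptions both are continuous (Lemma \ref{lem:reg}). Hence the free boundary $\p\{u=0\}\cap\Sigma$ is contained in
\[
Z(u):=\{x\in\Sigma:u(x)=\mu(x)=0\}.
\]
A point $x_0\in Z(u)$ is \emph{regular} if $\limsup_{r\to0}r^{-3/2}\sup_{B_r(x_0)}u>0$. We write $\Deg(u)$ for the set of all other points of $Z(u)$. It includes the interior points of the contact region where the pressure vanishes.

\subsection{Main results}
Following \cite{HSY92}, a Borel subset of a Fr\'echet space is \emph{prevalent} if some compactly supported probability measure gives full measure to all its translates. Prevalent sets are dense.

\begin{thm}\label{thm:main}
For every $n\ge1$ there is an open set $\mathcal U$ of elasticity tensors, containing all the isotropic ones, with the following property. Assume that $\mathsf C(x)\in\mathcal U$ for $x\in\Sigma$. Then the minimizer of \eqref{eq:elastic} satisfies $\Deg(u)=\emptyset$
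\begin{itemize}
\item[(a)] for a prevalent set of gaps $g$, when $F$ is fixed;
\item[(b)] for a prevalent set of loads $F$, when $g$ is fixed;
\item[(c)] for a prevalent set of smooth perturbations of $F$ supported in any given closed ball in $\Omega$, provided $\mathsf C$ is isotropic or analytic throughout $\Omega$.
\end{itemize}
The condition $\Deg(u)\cap K=\emptyset$ is open for every compact $K\subset\Sigma$. When $\Deg(u)=\emptyset$, the set $Z(u)$ is a $C^{1,1/4}$ hypersurface of $\Sigma$, with $u>0$ on one side and $\mu>0$ on the other.
\end{thm}

We deduce this from a result on obstacle problems of order one. Let $\Sigma$ be a smooth open subset of a closed Riemannian $n$-manifold, possibly the whole manifold, and let $H=H^{1/2}(\Sigma)$. We call a bounded, symmetric and coercive operator $A:H\to H^*$ \emph{admissible} if
\begin{itemize}
\item $\chi A\chi$ is a classical pseudodifferential operator of order one for every $\chi\in C_c^\infty(\Sigma)$;
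\item $Av$ is smooth on every open set where $v$ vanishes.
\end{itemize}
Its principal symbol $a_1(x,\xi)$ is then real and even in $\xi$. Fix a large integer $k_0=k_0(n)$. We say that $A$ is \emph{$\delta$-isotropic} if for every $x\in\Sigma$ there is a linear isomorphism $T:\R^n\to T_x^*\Sigma$ with $\|a_1(x,T\cdot)-1\|_{C^{k_0}(\mathbb S^{n-1})}<\delta$.

For $f$ in the Fr\'echet space $\mathcal F:=H^*\cap C^3_{\rm loc}(\Sigma)$, let $u\in H$ be the solution of
\begin{equation}\label{eq:VI}
u\ge0,\qquad\mu:=Au-f\ge0,\qquad\langle\mu,u\rangle=0.
\end{equation}

\begin{thm}\label{thm:abstract}
There is $\delta=\delta(n)>0$ such that the following holds for every admissible $\delta$-isotropic $A$. Let $\sum_{i\ge1}f_i$ be an absolutely convergent series in $\mathcal F$ such that the closed span of the $f_i$ contains $C_c^\infty(\Sigma)$. Then, for every $f\in\mathcal F$ and almost every $t\in[-1,1]^{\N}$, the solution $u_t$ of \eqref{eq:VI} with datum $f+\sum t_if_i$ satisfies $\Deg(u_t)=\emptyset$.
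\end{thm}

\begin{obs}
The kernel of $A$ may change sign, and the lower order terms need not be small. Hence the curvature of the body and the variation of its moduli are unrestricted. For $n=1$ the condition on the symbol always holds, so $\mathcal U$ consists of all tensors.
\end{obs}

\begin{obs}
Theorem \ref{thm:abstract} also applies to the Dirichlet-to-Neumann map of a scalar equation, with no restriction on the dimension. It does not imply the statement of \cite{FT23} about almost every member of a \emph{given} monotone family.
\end{obs}

\begin{obs}
We do not treat strongly anisotropic materials. We also do not address $C^\infty$ regularity near regular points, which is proved in \cite{RS22} in the flat, homogeneous and isotropic case.
\end{obs}

\subsection{Plan of the paper}
Section \ref{sec:prelim} sets up the blow-up procedure and ends with a sketch of the proof. Section \ref{sec:liouville} contains the Carleman inequality and the resulting Liouville theorem. In Section \ref{sec:persist} we turn this into lower bounds at all scales. In Section \ref{sec:points} we classify the points of $Z(u)$. The theorems are proved in Section \ref{sec:proof}.

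\section{Preliminaries}\label{sec:prelim}

We write $B_r$ for balls in $\R^n$, $\mathcal B_r^+$ for half-balls in $\R^{n+1}_+=\{(x,y):y>0\}$, and $\Lambda=(-\Delta)^{1/2}$. We fix $0\le\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ on $B_{3/4}$.

\subsection{Flat operators and pairs}\label{ss:flat}
A real operator $A=a(x,D)$ on $\R^n$ is \emph{$\delta$-flat} if $a=a_1+a_0$, where $a_1$ is real, even and $1$-homogeneous in $\xi$, and
\[
|\xi|^{-1}\big|\p_x^\alpha\p_\xi^\beta(a_1-|\xi|)\big|+\big|\p_x^\alpha\p_\xi^\beta a_0\big|\le\delta|\xi|^{-|\beta|},\qquad|\alpha|+|\beta|\le k_0.
\]
The rescaled operator $\tilde A$, with symbol $r\,a(x_0+rx,\xi/r)$ and $r\le1$, is again $\delta$-flat. Splitting the symbol at $|\xi|=1$, the standard estimates for pseudodifferential operators give the following, after composing on both sides with cutoffs.
\begin{itemize}
\item $A-\Lambda$ has norm at most $C\delta$ from $H^s$ to $H^{s-1}$ for $0\le s\le1$, from $W^{1,q}$ to $L^q$ for $1<q<\infty$, and from $C^{1,1/4}$ to $C^{1/4}$.
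\item $a_0(x,D)$, and the commutators $[A,\eta]$ with smooth $\eta$, are bounded on $L^q$, $C^{1/4}$ and $C^{1,1/4}$.
\end{itemize}
Moreover, the kernel $k$ of $A-\Lambda$ satisfies
\begin{equation}\label{eq:kernel}
|\p_x^\alpha k(x,z)|\le C\delta|x-z|^{-n-1-|\alpha|},\qquad0<|x-z|\le2,\quad|\alpha|\le3.
\end{equation}

A \emph{pair} is an element $p=(w,\nu)$ of $H^{1/2}\times H^{-1/2}$ supported in $\overline B_1$. Its \emph{source} is $f=Aw-\nu$, and its \emph{size} is
\[
\|p\|:=\|w\|_{L^2}+\|\nu\|_{H^{-1}}+\|D^3f\|_{L^\infty(B_{1/2})}.
\]
By interpolation, $\|f\|_{C^2(B_{1/2})}\le C\|p\|$. The pair is \emph{complementary} if $w,\nu\ge0$ and $\langle\nu,w\rangle=0$. It is \emph{monotone} if
\[
\langle\nu,\eta^2w\rangle\le0\qquad\text{for all }\eta\in C_c^\infty(\R^n).
\]
Complementary pairs are monotone, and so is the difference of any two of them.

For $x_0\in\overline B_{1/4}$ we put
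\[
N(r)=N(x_0,r,p):=r^{-n/2}\big(\|w\|_{L^2(B_r(x_0))}+\|\nu\|_{H^{-1}(B_r(x_0))}\big),
\]
where the last norm is dual to $\|\nabla\cdot\|_{L^2}$ on $H^1_0$. The quantity $r^{n/2}N$ increases with the ball, and $N(r)\le Cr(\|w\|_{L^2}+\|\nu\|_{H^{-1}})$ for $r\ge1$.

The \emph{rescaling} of $p$ at $x_0$, with radius $r\le1/4$ and height $h>0$, is
\[
\tilde p=(\tilde w,\tilde\nu):=h^{-1}\big(w(x_0+r\cdot),\,r\nu(x_0+r\cdot)\big).
\]
Its source for $\tilde A$ is $\tilde f=h^{-1}rf(x_0+r\cdot)$, and $N(0,R,\tilde p)=N(Rr)/h$. Suppose that
\begin{equation}\label{eq:growth}
N(0,R,\tilde p)\le C_0R^3\qquad\text{for all }R\ge1.
\end{equation}
If $Rr\le1/2$ and $\chi\in C_c^\infty$ equals $1$ near $\overline B_R$, then summing \eqref{eq:kernel} over dyadic annuli gives
\begin{equation}\label{eq:tail}
\big|D^3\tilde A\big((1-\chi)\tilde w\big)\big|\le C_{\chi,R}\,C_0\quad\text{in }B_R.
\end{equation}
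In particular, $\zeta\tilde p$ is a pair with
\begin{equation}\label{eq:reloc}
\|\zeta\tilde p\|\le C\big(C_0+\|D^3\tilde f\|_{L^\infty(B_{1/2})}\big).
\end{equation}

Problem \eqref{eq:VI} reduces locally to this setting. Given a point of $\Sigma$, choose coordinates centered there in which $T$ is the identity. Rescale by a small factor, and interpolate the symbol with $|\xi|$ outside $B_2$. The result is a $C\delta$-flat operator that agrees with $A$ in $B_1$ on functions supported in $B_1$. We call this a \emph{flat chart}. In it, we replace $(w,\nu)\in H\times H^*$ by the pair $\zeta(w,\nu)$. In $B_{1/2}$ this changes the source by $A((1-\zeta)w)$, whose $C^3$ norm is at most $C\|w\|_H$ by the closed graph theorem.

Until Section \ref{sec:proof}, $A$ is a $\delta$-flat operator, and $\delta$ is small depending only on $n$.

\subsection{Regularity and compactness}

\begin{lem}\label{lem:reg}
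If $p=(u,\mu)$ is complementary, then
\[
\|u\|_{C^{1,1/4}(B_{3/8})}+\|\mu\|_{C^{1/4}(B_{3/8})}\le C\|p\|.
\]
\end{lem}

\begin{proof}
Let $Sh$ be the solution of the obstacle problem on $\R^n$ for $1+\Lambda$, with zero obstacle and datum $h$. The map $S$ is Lipschitz from $H^{-1/2}$ to $H^{1/2}$. For $h\in L^2$, the Lewy--Stampacchia inequality $h\le(1+\Lambda)Sh\le h^+$ (see \cite{GM15}) gives
\[
\|Sh\|_{W^{1,q}}\le C\|h\|_{L^q},\qquad\|Sh\|_{C^{1/4}}\le C\|h\|_{L^\infty}.
\]
We also have $\|Sh\|_{C^{1,1/4}}\le C\|h\|_{C^{1/4}}$. To see this, subtract from the harmonic extension of $Sh$ a local harmonic function with Neumann datum $h-Sh$. Then use the $C^{1,1/4}$ estimate for the scalar thin obstacle problem with a $C^{1,1/4}$ obstacle \cite{RS17}.

Take $0\le\eta,\chi\in C_c^\infty(B_{1/2})$ with $\chi=1$ near $\supp\eta$, and put $E=\chi(A-\Lambda)\chi$. Then $\eta u$ is a fixed point of $v\mapsto S(h-Ev)$, where
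\[
h=\eta u+(1-\chi)\Lambda(\eta u)+\chi[A,\eta]u+\eta f.
\]
For small $\delta$ this map is a contraction of $H^{1/2}$. If $u\in L^q$ near $\supp\chi$, with $q\ge2$, then $h\in L^2\cap L^q$. The iterates of $0$ then stay bounded in $W^{1,q}$, and so $\eta u\in W^{1,q}$. After finitely many steps, $u$ is locally $C^{1/4}$. The same argument in $C^{1,1/4}$ gives the bound for $u$, and $\mu=Au-f$ gives the other one.
\end{proof}

Let $\mathcal W$ be the class of harmonic functions $W\in H^1_{\rm loc}(\overline{\R^{n+1}_+})$ with the following two properties. First,
\begin{equation}\label{eq:class}
\int\nabla W\cdot\nabla(\eta^2W)\le0\qquad\text{for all }\eta\in C_c^\infty(\R^{n+1}).
\end{equation}
This implies Caccioppoli's inequality $\int\eta^2|\nabla W|^2\le4\int W^2|\nabla\eta|^2$. Second, if $N$ is computed at the origin from the Cauchy data $(W,-\p_yW)|_{y=0}$, then
\begin{equation}\label{eq:ext}
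\|W(R\cdot)\|_{H^1(\mathcal B_1^+)}\le C\sup_{\rho\ge R}(R/\rho)^3N(\rho)<\infty\qquad\text{for all }R>0.
\end{equation}
If $W\not\equiv0$, then $N(R)>0$ for every $R$, by uniqueness in the Cauchy problem.

\begin{lem}\label{lem:compact}
Let $A_j$ be $\delta_j$-flat with $\delta_j\to0$. Let $\tilde p_j$ be rescalings of monotone pairs, with radii tending to $0$, that satisfy \eqref{eq:growth} uniformly. Assume that for every $R$ we have $\tilde f_j\to0$ in $L^2(B_R)$ modulo polynomials of degree at most two. Then a subsequence of $\tilde p_j$ converges in $L^2_{\rm loc}\times H^{-1}_{\rm loc}$ to the Cauchy data of some $W\in\mathcal W$.

If the pairs are complementary and $D^3\tilde f_j$ is locally bounded, then the convergence is locally uniform and $W$ solves the thin obstacle problem.
\end{lem}

\begin{proof}
\textit{Step 1.} Fix $R$, and $\chi$ as in \eqref{eq:tail}. The functions
\[
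g_j:=\tilde\nu_j-\tilde A_j(\chi\tilde w_j)=\tilde A_j((1-\chi)\tilde w_j)-\tilde f_j
\]
are bounded in $H^{-1}(B_R)$, and in $L^2(B_R)$ modulo quadratic polynomials. Hence they are bounded in $L^2(B_R)$. For $\eta\in C_c^\infty(B_R)$, monotonicity gives
\[
0\ge\langle\tilde A_j(\eta\tilde w_j),\eta\tilde w_j\rangle+\langle[\eta,\tilde A_j]\chi\tilde w_j+\eta g_j,\eta\tilde w_j\rangle\ge c\|\eta\tilde w_j\|^2_{H^{1/2}}-C.
\]
So a subsequence converges to some $(w,\nu)$, weakly in $H^{1/2}_{\rm loc}\times H^{-1/2}_{\rm loc}$ and strongly in $L^2_{\rm loc}\times H^{-1}_{\rm loc}$. Lower semicontinuity in the same inequality yields $\langle\nu,\eta^2w\rangle\le0$. By \eqref{eq:kernel} and \eqref{eq:growth},
\[
\langle\nu,D^3\psi\rangle=\int w\,\Lambda D^3\psi\qquad\text{for all }\psi\in C_c^\infty(\R^n).
\]

\textit{Step 2.} Let $P(X,z)$ be the Poisson kernel of the half-space, and let $P_3$ be its Taylor polynomial of degree three in $X$ at $0$. Take $\chi=1$ on $B_4$ and set
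\[
W_1(X)=\int\big(P(X,z)-(1-\chi(z))P_3(X,z)\big)w(z)\,dz.
\]
The kernel is $O(|z|^{-n-4})$, so $W_1$ is well defined. It is harmonic, lies in $H^1_{\rm loc}$, and has trace $w$. By Step 1, its Neumann datum differs from $\nu$ by a polynomial of degree at most two. Adding a harmonic polynomial that is odd in $y$, we obtain $W$ with Cauchy data $(w,\nu)$.

Inequality \eqref{eq:class} is a restatement of $\langle\nu,\eta^2w\rangle\le0$. The construction bounds $\|W\|_{L^2(\mathcal B_2^+)}$ by $C\sup_{\rho\ge1}\rho^{-3}N(\rho)$, and Caccioppoli's inequality gives \eqref{eq:ext} for $R=1$. Since $W$ is determined by its Cauchy data, scaling gives \eqref{eq:ext} for all $R$.

The last assertion follows from \eqref{eq:reloc} and Lemma \ref{lem:reg}, applied at each fixed multiple of the radius.
\end{proof}

\subsection{Entire solutions}
We recall some facts about the scalar thin obstacle problem. Almgren's frequency is nondecreasing, and it is constant only for homogeneous solutions. Its limits at $0$ and, when finite, at infinity are degrees of homogeneous solutions. The only degree in $(1,2)$ is $3/2$, and the solutions of degrees $3/2$ and $2$ are classified \cite{ACS08}. Franceschini and Savin proved that there is no degree in $(2,3)$ \cite{FS24}. Together with \eqref{eq:ext}, these facts give the following.

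\begin{lem}\label{lem:entire}
Let $W\in\mathcal W$ solve the thin obstacle problem. Assume that $N(R)\le C\max\{R^a,R^b\}$ for all $R>0$, where $1<a\le b<3$.
\begin{itemize}
\item[(a)] If $b<2$, then $W=c\re(x\cdot e+iy)^{3/2}$ with $c\ge0$ and $|e|=1$.
\item[(b)] If $a>3/2$, then $W$ is a $2$-homogeneous harmonic polynomial, even in $y$ and nonnegative on $\{y=0\}$.
\item[(c)] If $a>2$, then $W\equiv0$.
\end{itemize}
\end{lem}

\subsection{Sketch of the proof}
In \cite{FRS20,FT23} one shows that two ordered solutions with nearby degenerate points have very close parameters. We prove an estimate of this kind for $n+1$ parameters, and without any order.

The difference of two solutions is a monotone pair. The main point is that such a pair, once it behaves like an affine function on a long range of scales, cannot decay faster than $r^{2+\eps}$ at smaller scales. No information on the contact sets is needed for this. If both contact sets are close to hyperplanes, the rate improves to $r^{1+\eps}$. We compare these rates with the decay of the solutions themselves at degenerate points.

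\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{|c|c|c|}
\hline
Degenerate point & Each solution & Their difference\\ \hline
Quadratic & $\lesssim r^{2-\eps}$ & $\gtrsim|t-t'|\,r^{1+\eps}$\\ \hline
Higher order & $\lesssim r^{3-\eps}$ & $\gtrsim|t-t'|\,r^{2+\eps}$\\ \hline
\end{tabular}
\end{center}

In both cases, degenerate points $x$ and $x'$ force $|t-t'|\lesssim|x-x'|^{1-2\eps}$. This holds when $t-t'$ lies in a suitable space of dimension $n+1$. Since $x$ has only $n$ coordinates, the bad parameters form a null set.

\section{A Liouville theorem at frequency two}\label{sec:liouville}

The class $\mathcal W$ contains two kinds of $2$-homogeneous polynomials: those with $\nu=0$ and those with $w=0$. We separate them by using a rate slightly below $2$ for the first kind and slightly above $2$ for the second. For a pair, or for the Cauchy data of $W\in\mathcal W$, put
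\[
s(r):=\frac{\|\nu\|_{H^{-1}(B_r(x_0))}-\|w\|_{L^2(B_r(x_0))}}{\|\nu\|_{H^{-1}(B_r(x_0))}+\|w\|_{L^2(B_r(x_0))}}\in[-1,1],
\]
with $s(r)=0$ if $N(r)=0$. Let $r_k=e^{-k}$, and define the \emph{adapted weights} by
\begin{equation}\label{eq:weights}
m_0=1,\qquad m_k/m_{k-1}=e^{-2-\eps s(r_k)},\qquad k\in\mathbb Z.
\end{equation}
The goal of this section is the following result.

\begin{prop}\label{prop:liouville}
There is $\eps_0(n)>0$ such that the following holds for $0<\eps\le\eps_0$. If $W\in\mathcal W$ and $\sup_{k\in\mathbb Z}N(r_k)/m_k<\infty$, then $W\equiv0$.
\end{prop}

Carleman inequalities were applied to a single solution of the thin obstacle problem in \cite{KRS16}. For a difference of solutions, the only boundary information is the sign of $W\p_yW$. The inequality below uses nothing else.

Let $\mathbb S_+$ be the upper unit hemisphere in $\R^{n+1}$, and let $\p_o$ be the outer conormal derivative on its boundary. If $W$ is harmonic, then $V(\tau,\omega)=e^{-2\tau}W(e^\tau\omega)$ solves
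\[
\mathcal LV:=V_{\tau\tau}+(n+3)V_\tau+\Delta_{\mathbb S}V+\lambda V=0,\qquad\lambda=2(n+1).
\]
We split $L^2(\mathbb S_+)$ into \emph{sectors} $l=0,1,\dots$, according to the degree of spherical harmonics in $x/|x|$. Let $J$ be $-1$ on the sector $l=1$ and $+1$ on all the others. Let $\Pi$ be the orthogonal projection onto the $2$-homogeneous harmonic polynomials of $\R^{n+1}$. These are spanned by $|x|^2-ny^2$ (sector $0$), the $yx_i$ (sector $1$), and the harmonic quadratic forms in $x$ (sector $2$).

Suppose that a $\gamma$-homogeneous harmonic function has trace $|x|^\gamma Y$, where $Y$ is a spherical harmonic of degree $l$. Its Neumann datum is then $\sigma_l(\gamma)|x|^{\gamma-1}Y$, with
\[
\sigma_l(\gamma)=2\,\frac{\Gamma\big(\frac{l+1-\gamma}2\big)\,\Gamma\big(\frac{l+n+\gamma}2\big)}{\Gamma\big(\frac{l-\gamma}2\big)\,\Gamma\big(\frac{l+n-1+\gamma}2\big)}.
\]
This follows from the Fourier transform of $|x|^\gamma Y$ \cite[Chapter IV]{SW71} and analytic continuation in $\gamma$.

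\begin{lem}\label{lem:gamma}
Put $\rho_0(\xi)=\sigma_0(2+i\xi)$ and $\rho_1(\xi)=1/\sigma_1(2+i\xi)$. For every $\xi_0$ there is $c>0$ such that $\re\rho_l(\xi)\ge c\xi^2$ for $|\xi|\le\xi_0$ and $l=0,1$.
\end{lem}

\begin{proof}
We may take $\xi>0$. For integers $m$ let
\[
\vartheta_m=\arg(m+i\xi)\in(0,\pi),\qquad S_m=\sum_{k\ge0}(-1)^k\vartheta_{m+k}.
\]
Gauss's product formula gives $\arg\sigma_l(2+i\xi)=S_{l+n+1}-S_{l-2}$. From $\vartheta_{-m}=\pi-\vartheta_m$ and $S_m=\vartheta_m-S_{m+1}$ we obtain $S_{-1}=\frac\pi2-S_2$ and $S_{-2}=\frac\pi2-S_3$. Hence
\[
\re\rho_l=|\rho_l|\sin\big(S_{3-l}+S_{l+n+1}\big).
\]
For $m\ge1$ we have $\vartheta_m-\vartheta_{m+1}\le S_m\le\vartheta_m<\pi/2$, so the sine is at least $c\xi$. Finally, the only real zero of $\rho_l$ is a simple zero at $\xi=0$. Thus $|\rho_l|\ge c\xi$.
\end{proof}

For $X\in H^1(\R\times\mathbb S_+)$ with $\mathcal LX\in L^2$, define
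\begin{align*}
Q(X)&=\iint X_\tau^2+|\nabla_{\mathbb S}X|^2-\lambda X^2+X\,\mathcal LX,\\
D(X)&=\iint X_\tau^2+(X-\Pi X)^2.
\end{align*}
For smooth $X$, the form $Q(X)$ is the boundary integral of $X\p_oX$.

\begin{lem}\label{lem:carleman}
There are $\kappa,C>0$, depending only on $n$, such that
\[
Q(X)\ge\iint\mathcal LX\cdot JX+\kappa D(X)-C\iint(\mathcal LX)^2.
\]
\end{lem}

\begin{proof}
Take the Fourier transform in $\tau$. For fixed $\xi$, write $v=\hat X(\xi)$ and $F=(\Delta_{\mathbb S}+z)v$, where $z=\lambda-\xi^2+i(n+3)\xi$. With norms taken in $L^2(\mathbb S_+)$, we must show that
\begin{equation}\label{eq:fourier}
\begin{split}
q(v)&:=\|\nabla v\|^2+(\xi^2-\lambda)\|v\|^2+\re(F,v)\\
&\ge\re(F,Jv)+\kappa\big(\xi^2\|v\|^2+\|v-\Pi v\|^2\big)-C\|F\|^2.
\end{split}
\end{equation}
Every term splits orthogonally over the spherical harmonics in $x/|x|$.

On the sum of the sectors $l\ge2$, the lowest Neumann eigenvalue is $\lambda$, and its eigenspace is the range of $\Pi$. The spectral gap gives \eqref{eq:fourier} there. In the sectors $l=0,1$, the inequality is immediate for $|\xi|\ge\xi_0(n)$.

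Now let $l\in\{0,1\}$ and $|\xi|\le\xi_0$. Let $v$ be a function of $y$ times a real unit spherical harmonic $Y$ of degree $l$. The Dirichlet eigenvalues in sector $0$ and the Neumann eigenvalues in sector $1$ correspond to odd degrees, so they differ from $z$. We can therefore write
\[
v=\alpha\Theta_\xi+v_1,\qquad(\Delta_{\mathbb S}+z)\Theta_\xi=0,\qquad\|v_1\|_{H^2}\le C\|F\|,
\]
with the following values on $\p\mathbb S_+$:
\begin{align*}
v_1&=0,&\Theta_\xi&=Y,&\p_o\Theta_\xi&=\rho_0Y&&\text{if }l=0,\\
\p_ov_1&=0,&\p_o\Theta_\xi&=Y,&\Theta_\xi&=\rho_1Y&&\text{if }l=1.
\end{align*}
Here $\Theta_0$ is real, $\Pi\Theta_0=\Theta_0$, and $\|\Theta_\xi-\Theta_0\|\le C|\xi|$. Green's formula reads $\int F\Theta_\xi=\int_{\p\mathbb S_+}(\Theta_\xi\p_ov_1-v_1\p_o\Theta_\xi)$. It gives
\begin{align*}
q(v)=\re\int_{\p\mathbb S_+}\bar v\,\p_ov&=|\alpha|^2\re\rho_l+(-1)^l\re\int F\bar\alpha\Theta_\xi\\
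&\ge c\xi^2|\alpha|^2+\re(F,Jv)-C|\xi||\alpha|\|F\|-C\|F\|^2,
\end{align*}
where we used Lemma \ref{lem:gamma}. Since $\xi^2\|v\|^2+\|v-\Pi v\|^2\le C(\xi^2|\alpha|^2+\|F\|^2)$, we obtain \eqref{eq:fourier}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:liouville}]
\textit{Step 1.} Fix $0\le\varrho\in C_c^\infty(0,1)$ with integral one. Define $\phi$ by $\phi(0)=0$ and
\[
\phi'(\tau)=b(\tau):=\eps s(r_k)\varrho(\tau+k)+\eps^2\tanh\tau\qquad\text{on }I_k=[-k,1-k].
\]
Then $|b|+|b'|\le C\eps$ and $e^{\phi(-k)}=e^{2k}m_k(\cosh k)^{\eps^2}$. By the hypothesis and \eqref{eq:ext}, the function $X=e^{-\phi}V$ belongs to $H^1(\R\times\mathbb S_+)$.

For $\psi\in C_c^\infty(\R)$, the number $Q(\psi V)$ equals the left side of \eqref{eq:class} with $\eta^2=\psi(\tau)^2e^{-(n+3)\tau}$. By truncation, $Q(X)\le0$. Moreover,
\[
\mathcal LX=-2bX_\tau-\big(b'+b^2+(n+3)b\big)X.
\]
Put $j(\tau)=\int_{\mathbb S_+}X\,JX$. Since $\int(bj)'=0$, we have $\iint\mathcal LX\cdot JX=-\int((n+3)b+b^2)j$. For small $\eps$, Lemma \ref{lem:carleman} therefore gives
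\begin{equation}\label{eq:sum}
\sum_{k\in\mathbb Z}\Big(\frac\kappa2D_k-(n+3)\eps\,s(r_k)\int_{I_k}\varrho(\tau+k)j(\tau)\,d\tau-C\eps^2E_k\Big)\le0.
\end{equation}
Here $D_k$ and $E_k$ are the contributions of $I_k$ to $D(X)$ and to $\iint X^2$.

\textit{Step 2.} We claim that there is $\eta_0(n)>0$ such that, for small $\eps$,
\begin{equation}\label{eq:window}
D_k<\eta_0E_k\quad\Longrightarrow\quad-s(r_k)\int_{I_k}\varrho(\tau+k)j(\tau)\,d\tau\ge\tfrac12E_k.
\end{equation}
Otherwise, after rescaling and normalizing, there are counterexamples $W_i$ with $k=0$, $E_0=1$, $D_0\to0$ and $\eps_i\to0$. A subsequence converges in $L^2(\mathcal B_e^+\setminus\mathcal B_1^+)$ to a $2$-homogeneous harmonic polynomial $W_\infty$ with $\int_{\mathbb S_+}W_\infty^2=1$.

By Caccioppoli's inequality, $W_i$ is bounded in $H^1(\mathcal B_2^+)$. By analyticity it converges weakly to $W_\infty$ in this half-ball. Hence the Cauchy data converge in $L^2(B_1)\times H^{-1}(B_1)$. Inequality \eqref{eq:class} passes to the limit and gives $W_\infty\p_yW_\infty\ge0$ on $\{y=0\}$.

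This product is a homogeneous cubic polynomial, and therefore odd. So one of its factors vanishes identically. If $W_\infty=0$ on $\{y=0\}$, then $W_\infty$ lies in sector $1$; thus $s(1)\to1$ and $j\to-1$. If $\p_yW_\infty=0$ there, then $W_\infty$ lies in sectors $0$ and $2$; thus $s(1)\to-1$ and $j\to1$. In both cases $-s(1)\int\varrho j\to1$, a contradiction.

\textit{Step 3.} By \eqref{eq:window}, the $k$-th term of \eqref{eq:sum} is at least
\[
\Big(\min\Big\{\frac{\kappa\eta_0}2-C\eps,\ \frac{n+3}2\eps\Big\}-C\eps^2\Big)E_k.
\]
The coefficient is positive for small $\eps$. Hence $X\equiv0$.
\end{proof}

From now on we fix $\eps\le\eps_0$ with $0<\eps<1/(2n+2)$.

\section{Lower bounds at all scales}\label{sec:persist}

We now derive a three-annulus estimate, in the spirit of Simon \cite{Sim83}. Fix $x_0\in\overline B_{1/4}$, $0<\rho\le1/4$ and $d\ge0$. We consider a pair $p=(w,\nu)$ and weights $m_k$ in one of three situations.
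\begin{itemize}
\item[(I)] $p$ is complementary, $m_k=r_k^{3-\eps}$, and $d=0$.
\item[(II)] $p$ is monotone, $m_k$ are its adapted weights \eqref{eq:weights}, and $d=0$.
\item[(III)] $p$ is monotone and $m_k=r_k^{1+\eps}$. For every $r\in(0,\rho]$ with $r\ge d$, the set $\supp\nu\cap B_r(x_0)$ is within distance $2\theta r$ of a union of two affine hyperplanes.
\end{itemize}
Put $G_k=N(r_k)/m_k$, and let $M\ge\|w\|_{L^2}+\|\nu\|_{H^{-1}}+\|D^3f\|_{L^\infty(B_\rho(x_0))}$.

\begin{prop}\label{prop:persist}
There are $\delta,\theta,c>0$, depending only on $n$, and $C_\rho\ge1$, depending also on $\rho$, such that the following holds in each situation. If $G_k>C_\rho M$ for some $k\ge0$, then
\[
G_i\ge c\max_{0\le l\le i}G_l\qquad\text{for all }i\ge k\text{ with }r_i\ge d.
\]
If moreover $d=0$, then $G_i\to\infty$.
\end{prop}

\begin{proof}
\textit{Step 1.} We claim that there are $\delta,\theta,L$ with the following property. If
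\[
G_l=\max_{0\le i\le l}G_i>M\qquad\text{and}\qquad d\le r_l\le e^{-L}\rho,
\]
then $G_{l'}\ge2G_l$ for some $l'\in(l,l+L]$.

Suppose not, and take counterexamples with $\delta,\theta\to0$ and $L\to\infty$. Rescale them with radius $r_l$ and height $h=N(r_l)$. We have $m_i/m_{i-1}\ge e^{-3}$ in all situations. Hence $h\ge r_l^3M$, condition \eqref{eq:growth} holds, and $|D^3\tilde f|\le r_l$ on $B_{e^L}$.

Lemma \ref{lem:compact} gives a limit $W\in\mathcal W$ with $N(1)=1$ and
\[
N(r_i)\le2m_i\qquad\text{for all }i\in\mathbb Z.
\]
In situation (II) the $m_i$ here are the adapted weights of $W$. Indeed, $N$ is positive at every radius for $W$, so the numbers $s(r_i)$ converge.

In situation (I) this contradicts Lemma \ref{lem:entire}(c), and in situation (II) it contradicts Proposition \ref{prop:liouville}. In situation (III), the Neumann datum of $W$ lies in $H^{-1/2}_{\rm loc}$ and is supported, in each ball, on two hyperplanes. Hyperplanes have zero $H^{1/2}$ capacity, so this datum vanishes. The even extension of $W$ is then entire harmonic, and is bounded by $CR^{1+\eps}$ on the ball of radius $R$ for all $R>0$. Hence $W\equiv0$, again a contradiction.

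\textit{Step 2.} Choose $C_\rho\ge1$ so that $G_l\le C_\rho M$ whenever $l\ge0$ and $r_l>e^{-L}\rho$. Given $i$ as in the statement, let $l$ maximize $G$ on $\{0,\dots,i\}$. Step 1 applies to $l$ and gives $G_{l'}\ge2G_l$, necessarily with $i<l'\le i+L$. Since $r^{n/2}N(r)$ is nondecreasing, $G_i\ge e^{-(3+n/2)L}G_{l'}$.

When $d=0$, repeated use of Step 1 shows that $G$ is unbounded, and so $G_i\to\infty$.
\end{proof}

\section{Regular, quadratic and higher order points}\label{sec:points}

In this section $p=(u,\mu)$ is a complementary pair of finite size, and $Z=\{u=\mu=0\}\cap\overline B_{1/4}$.

\subsection{Regular points}
A \emph{profile} at $x_0$ is a couple of the form
\[
P=c\,\Big(\big((x-x_0)\cdot e\big)_+^{3/2},\ \tfrac32a_1(x_0,e)\big((x-x_0)\cdot e\big)_-^{1/2}\Big),\qquad c\ge0,\quad|e|=1.
\]
The next proof combines linearization, as in \cite{And16}, with a blow-up argument of the kind used in \cite{CRS17}.

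\begin{prop}\label{prop:expansion}
For every $x_0\in Z$ there is a profile $P_{x_0}$ such that
\[
N(x_0,r,p-P_{x_0})\le C\|p\|\,r^{2-\eps}\qquad\text{for }0<r\le1/2,
\]
where $C$ depends only on $n$.
\end{prop}

\begin{proof}
\textit{Step 1.} The source $f_P$ of the complementary pair $\zeta P$ satisfies
\begin{equation}\label{eq:fP}
|f_P(x)-f_P(x_0)|\le Cc|x-x_0|\qquad\text{in }B_{1/8}(x_0).
\end{equation}
Indeed, write $A=a_1(x_0,D)+\sum_i(x-x_0)_iA_i+a_0(x,D)$, with $A_i$ of order one. On functions of $x\cdot e$, the first operator acts as $a_1(x_0,e)\Lambda$. So near $x_0$ it maps the first component of $\zeta P$ to the second, up to a smooth function. The $A_i$ map that component to bounded functions, and $a_0(x,D)$ maps it to a Lipschitz function.

\textit{Step 2.} Assume $\|p\|=1$ and put $\beta=2-\eps$. Let $E(r)$ be the minimum of $N(x_0,r,p-P)$ over all profiles, attained at $P^r$. By Lemma \ref{lem:reg}, $E(r)\le N(r)\le Cr^{5/4}$. Hence
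\[
\Theta:=\sup_{r\le1/2}\frac{E(r)}{\max\{r^\beta,\tau r^{5/4}\}}
\]
is finite for each $\tau>0$. It suffices to bound $\Theta$ independently of $\tau$. Indeed, differences of profiles are $3/2$-homogeneous and $\beta>3/2$, so summing over dyadic radii then gives the result.

Suppose that $\Theta\to\infty$ along a sequence of examples with $\delta\to0$. Choose $r$ where half the supremum is attained, and put $h=E(r)$. Then $hr^{-\beta}\to\infty$ and $r\to0$. Also $E(Rr)\le2h\max\{R^\beta,R^{5/4}\}$. Summing over dyadic radii,
\begin{equation}\label{eq:excess}
N(x_0,Rr,p-\zeta P^r)\le Ch\max\{R^\beta,R^{5/4}\}
\end{equation}
for $Rr\le1/2$. Taking $Rr=1/2$ shows that the coefficient of $P^r$ satisfies $c\le Chr^{-\beta}$. So \eqref{eq:excess} holds for all $R>0$, and $cr^2/h\to0$.

By \eqref{eq:fP}, Lemma \ref{lem:compact} applies to the rescalings of $p-\zeta P^r$ with radius $r$ and height $h$. Let $W$ be the limit. We may assume that the directions of $P^r$ converge to some $e$, and that $\tilde c=cr^{3/2}/h$ converges in $[0,\infty]$.

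If $\tilde c$ stays bounded, then the rescalings of $p$ also converge. By Lemma \ref{lem:entire}(a) their limit is a profile for $\Lambda$. Thus $E(r)/h\to0$, which is false.

If $\tilde c\to\infty$, then the rescalings of $p$ with height $\tilde ch$ converge locally uniformly to the profile with direction $e$ and coefficient one. It follows that $\p_yW=0$ on $\{y=0,\,x\cdot e>0\}$ and $W=0$ on $\{y=0,\,x\cdot e<0\}$. By separation of variables, the homogeneous $H^1_{\rm loc}$ solutions of this mixed problem have degrees $\frac12,\frac32,\frac52,\dots$ Bound \eqref{eq:excess} leaves only the degree $3/2$. That is,
\[
W=\alpha\re(x\cdot e+iy)^{3/2}+\tfrac32(x\cdot e')\re(x\cdot e+iy)^{1/2},\qquad e'\perp e.
\]
Now add $\alpha$ to $\tilde c$, and rotate the direction of the profile by $e'/\tilde c$. This changes the rescaled profile by the Cauchy data of $W$, up to $o(1)$ in $L^2(B_1)\times H^{-1}(B_1)$. Again $E(r)/h\to0$, a contradiction.
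\end{proof}

By \eqref{eq:reloc} and Lemma \ref{lem:reg}, the rescalings of $p$ at $x_0$ with height $r^{3/2}$ converge locally uniformly to the profile $P_{x_0}$, centered at the origin. Therefore $x_0$ is regular exactly when $P_{x_0}\ne0$, and
\begin{equation}\label{eq:deg}
x_0\in\Deg(u)\iff N(x_0,r,p)\le C\|p\|\,r^{2-\eps}\ \text{ for all }r\le1/2.
\end{equation}
Any larger constant gives the same condition. So degeneracy is preserved under limits of points and of pairs of bounded size.

\begin{cor}\label{cor:regular}
Near a regular point $x_0\in B_{1/4}$, the set $Z$ is a $C^{1,1/4}$ graph, with $u>0$ on one side and $\mu>0$ on the other.
\end{cor}

\begin{proof}
Write the first component of $P_z$ as $(v_z\cdot(x-z))_+^{3/2}$. For $z,z'\in Z$ at a small distance $d$, Proposition \ref{prop:expansion} gives
\[
\big\|(v_z\cdot x)_+^{3/2}-\big(v_{z'}\cdot(x-\tfrac{z'-z}d)\big)_+^{3/2}\big\|_{L^2(B_2)}\le Cd^{1/4}.
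\]
If $|v_z|$ is bounded below, we compare the two affine functions on a ball where $v_z\cdot x\ge|v_z|/2$. This gives
\[
|v_z-v_{z'}|\le Cd^{1/4},\qquad|v_{z'}\cdot(z'-z)|\le Cd^{5/4}.
\]
We apply this first with $z=x_0$, and then to all nearby $z,z'$.

Take a small cylinder around $x_0$ with axis $v_{x_0}$. We have $u>0$ on its top and $\mu>0$ on its bottom. The open sets $\{u>0\}$ and $\{\mu>0\}$ are disjoint, so every vertical segment meets $Z$. The two estimates show that it does so exactly once, and that the resulting graph is $C^{1,1/4}$. The signs on its two sides follow by connectedness.
\end{proof}

\subsection{Degenerate points}
Let $\theta$ be given by Proposition \ref{prop:persist}. We call a set \emph{thin} in $B_r(x_0)$ if its part in this ball lies in $\{|(x-x_0)\cdot e|\le\theta r\}$ for some unit vector $e$.

\begin{prop}\label{prop:dichotomy}
Every degenerate point $x_0\in Z$ is of at least one of the following types.
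\begin{itemize}
\item[(a)] \emph{Higher order:} $\sup_{r\le1}r^{\eps-3}N(x_0,r,p)<\infty$.
\item[(b)] \emph{Quadratic:} $\{u=0\}$ is thin in $B_r(x_0)$ for all small $r$.
\end{itemize}
\end{prop}

\begin{proof}
Suppose that (a) fails. Let $\tilde p$ be the rescaling with a small radius $r$ and height $N(r)$. Proposition \ref{prop:persist}, in situation (I), gives
\[
N(0,R,\tilde p)\le CR^{3-\eps}\quad\text{for }R\ge1,\qquad\text{and}\qquad N(r)\ge r^3\|p\|.
\]
By \eqref{eq:reloc}, $\|\zeta\tilde p\|\le C$. Applying \eqref{eq:deg} to this pair, we obtain $N(0,R,\tilde p)\le CR^{2-\eps}$ for $R\le1$. These constants depend only on $n$.

If (b) also failed along a sequence of examples with $\delta\to0$, we could choose such radii $r\to0$ at which the contact set is not thin. By Lemmas \ref{lem:compact} and \ref{lem:entire}(b), $\tilde u$ would converge uniformly in $B_1$ to a nonzero nonnegative quadratic form. The zero set of such a form lies in a hyperplane, a contradiction.
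\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:abstract}}\label{sec:proof}

\subsection{The linearized problem}
We return to the setting of Theorem \ref{thm:abstract}, and give $H$ the scalar product $\langle A\cdot,\cdot\rangle$. The solution of \eqref{eq:VI} is the projection of $A^{-1}f$ onto the cone $H_+$ of nonnegative functions. In particular, it is a Lipschitz function of $f\in H^*$.

We use a theorem of Mignot and Haraux \cite{Mig76,Har77}. The cone $H_+$ is polyhedric, and so the solution has a one-sided derivative in every direction $f'\in H^*$. This derivative is the projection $w$ of $A^{-1}f'$ onto
\[
\mathcal C:=\mathcal T\cap\{v:\langle\mu,v\rangle=0\},\qquad\mathcal T:=\overline{\R_+(H_+-u)}.
\]
We write $p'[f']=(w,Aw-f')$.

\begin{lem}\label{lem:linear}
For almost every $t$, the cone $\mathcal C$ associated with $u_t$ is a linear space. In that case it is stable under multiplication by $C_c^\infty(\Sigma)$, and it contains $C_c^\infty(\{u_t>0\})$.
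\end{lem}

\begin{proof}
By the theorems of Rademacher and Fubini, at almost every $t$ the map $t\mapsto u_t$ is differentiable with respect to each finite set of coordinates. The span of the $f_i$ is dense in $H^*$, because $C_c^\infty(\Sigma)$ is. So the projection onto $\mathcal C$ is linear, and $\mathcal C$ is a linear space.

If $0\le\chi\le1$, then multiplication by $\chi$ and by $1-\chi$ preserves $\mathcal T$. Since $\mu$ is nonnegative on $\mathcal T$, both also preserve $\mathcal C$. The case of general $\chi$ follows by linearity. The last assertion holds because $u_t$ is continuous.
\end{proof}

Fix such a $t$, a flat chart, and a degenerate point $x_0\in\overline B_{1/4}$ of $u_t$. If $x_0$ is of higher order, we use the weights of situation (II). Otherwise $x_0$ is quadratic, and we use those of situation (III). We call a pair \emph{dominant} if $\sup_kG_k=\infty$. This property depends only on the germ of the pair at $x_0$.

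For a finitely supported sequence $a$, write $f_a=\sum a_if_i$.

\begin{lem}\label{lem:directions}
There is a space $Y$ of dimension $n+1$, spanned by finitely supported rational sequences, such that $p'[f_a]$ is dominant for every $a\in Y\setminus\{0\}$.
\end{lem}

\begin{proof}
All the pairs in this proof are monotone, with $\nu$ in the annihilator $\mathcal C^\perp\subset H^*$. Thus $\nu$ is supported in $\{u_t=0\}$, and Proposition \ref{prop:persist} applies with $d=0$ and any small $\rho$.

\textit{Step 1.} Dominance is stable. Suppose that such pairs converge in $H\times H^*$ to a dominant pair, and that their sources are bounded in $C^3(B_\rho(x_0))$. They admit a common $M$, and the limit has $G_k>C_\rho M$ for some $k$. The limit has $N>0$ at all radii, so $G_k$ is continuous there. Hence the pairs eventually satisfy $G_k>C_\rho M$, and are dominant by Proposition \ref{prop:persist}.

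\textit{Step 2.} We first remove the constraint away from $x_0$. For small $R$ let
\[
\mathcal C_R=\{v\in H:\chi v\in\mathcal C\text{ for all }\chi\in C_c^\infty(B_R(x_0))\}.
\]
This closed space is stable under multiplication by $C_c^\infty(\Sigma)$. It contains $\mathcal C$ and all functions that vanish on $B_R(x_0)$. It increases as $R\downarrow0$, and the union is dense because points have zero $H^{1/2}$ capacity.

For an affine function $\ell$ on $\R^n$, let $w_\ell$ be the projection of $\zeta\ell$ onto $\mathcal C_R$. Put $\nu_\ell=A(w_\ell-\zeta\ell)$, which lies in $\mathcal C_R^\perp\subset\mathcal C^\perp$. Then $\langle\nu_\ell,\eta^2w_\ell\rangle=0$ for every cutoff $\eta$. The source $A(\zeta\ell)$ is smooth and independent of $R$, and $(w_\ell,\nu_\ell)\to(\zeta\ell,0)$ as $R\to0$.

For $\ell\ne0$ this limit is dominant, because $N(r)\ge cr$ and $m_k\le r_k^{1+\eps}$. By Step 1 and the compactness of the unit sphere, we can fix $R$ so that $(w_\ell,\nu_\ell)$ is dominant for all $\ell\ne0$.

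\textit{Step 3.} We now restore the constraint. Take $\chi\in C_c^\infty(B_R(x_0))$ equal to one near $x_0$, and put $f^\ell=A(\chi w_\ell)-\nu_\ell$. Since $\chi w_\ell\in\mathcal C$ and $\nu_\ell\in\mathcal C^\perp$, we have
\[
p'[f^\ell]=(\chi w_\ell,\nu_\ell).
\]
This pair is dominant for $\ell\ne0$. The datum $f^\ell=A(\zeta\ell)-A((1-\chi)w_\ell)$ is linear in $\ell$ and smooth near $x_0$.

For small $\rho$, we can approximate $f^\ell$ in $H^*\cap C^3(\overline B_\rho(x_0))$ by elements of $C_c^\infty(\Sigma)$, and hence by data $f_a$ with $a$ rational. We do this for a basis of the $(n+1)$-dimensional space of affine functions, and extend linearly. By Step 1 and compactness, a close enough approximation $\ell\mapsto a(\ell)$ makes $p'[f_{a(\ell)}]$ dominant for all $\ell\ne0$. In particular this map is injective, and we let $Y$ be its range.
\end{proof}

\subsection{Proof of the main results}

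\begin{proof}[Proof of Theorem \ref{thm:abstract}]
It suffices to consider the degenerate points in the ball $\overline B_{1/4}$ of one flat chart. Let $p_t=\zeta(u_t,\mu_t)$. These pairs have bounded size and depend continuously on $t$. By \eqref{eq:deg}, the set
\[
\mathcal S=\{(x,t)\in\overline B_{1/4}\times[-1,1]^\N:x\in\Deg(u_t)\}
\]
is compact. By Proposition \ref{prop:dichotomy}, it is covered by the compact sets
\begin{align*}
\mathcal S^3_j&=\{(x,t)\in\mathcal S:N(x,r,p_t)\le jr^{3-\eps}\text{ for all }r\le1\},\\
\mathcal S^2_j&=\{(x,t)\in\mathcal S:\supp\mu_t\text{ is thin in }B_r(x)\text{ for all }r\le1/j\},
\end{align*}
with $j\ge4$.

\textit{Step 1.} Let $\kappa\in\{2,3\}$ and $i\in\N$. Let $Y$ be a space of dimension $n+1$ spanned by finitely supported rational sequences. Define $\mathcal E=\mathcal E(\kappa,j,Y,i)$ as the set of $(x,t)\in\mathcal S_j^\kappa$ such that
\begin{equation}\label{eq:holder}
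|t'-t|\le i\,|x'-x|^{1-2\eps}
\end{equation}
for all $(x',t')\in\mathcal S^\kappa_j$ with $t'-t\in Y$ and $|t'-t|\le1/i$.

The complement of $\mathcal E$ in $\mathcal S_j^\kappa$ is $\sigma$-compact. So the projection of $\mathcal E$ to the $t$ variable is analytic, and hence measurable. By \eqref{eq:holder}, its intersection with any translate of $Y$ is locally the image of a subset of $\R^n$ under a $(1-2\eps)$-H\"older map. That intersection therefore has Hausdorff dimension at most
\[
\frac n{1-2\eps}<n+1.
\]
By Fubini's theorem, the projection of $\mathcal E$ is a null set.

\textit{Step 2.} There are countably many sets $\mathcal E$. It remains to show that they contain every $(x,t)\in\mathcal S$ for which $t$ is as in Lemma \ref{lem:linear}.

Take $\kappa=3$ if $x$ is of higher order, and $\kappa=2$ otherwise. Choose $j$ with $(x,t)\in\mathcal S_j^\kappa$, and take $Y$ from Lemma \ref{lem:directions}. If $(x,t)\notin\mathcal E(\kappa,j,Y,i)$ for every $i$, then there are $(x^i,t^i)\in\mathcal S_j^\kappa$ with $t^i-t\in Y$ and
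\begin{equation}\label{eq:contra}
i\,d_i^{1-2\eps}<|t^i-t|\le1/i,\qquad d_i:=|x^i-x|.
\end{equation}
Along a subsequence, $(t^i-t)/|t^i-t|$ converges to a unit vector $a\in Y$. The monotone pairs
\[
q_i=\frac{p_{t^i}-p_t}{|t^i-t|}
\]
have bounded size, and they converge to the dominant pair $\zeta p'[f_a]$.

If $\kappa=3$, the pairs $q_i$ are in situation (II) at $x$. If $\kappa=2$, they are in situation (III) with $d=d_i$ and $\rho=1/(2j)$, because $B_r(x)\subset B_{2r}(x^i)$ for $r\ge d_i$. As in Step 1 of Lemma \ref{lem:directions}, there is a fixed $k$ such that $q_i$ satisfies $G_k>C_\rho M$ for large $i$. Since $m_l\ge r_l^{\kappa-1+\eps}$, Proposition \ref{prop:persist} gives
\[
N(x,r_l,p_{t^i}-p_t)\ge c\,|t^i-t|\,r_l^{\kappa-1+\eps}\qquad\text{for all }l\ge k\text{ with }r_l\ge d_i.
\]
For the same radii, the definition of $\mathcal S_j^3$ or \eqref{eq:deg} gives
\[
N(x,r_l,p_{t^i}-p_t)\le2^{n/2}N(x^i,2r_l,p_{t^i})+N(x,r_l,p_t)\le Cr_l^{\kappa-\eps}.
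\]
We have $d_i\to0$. Take $r_l$ comparable to $d_i$, or let $l\to\infty$ if $d_i=0$. We obtain $|t^i-t|\le Cd_i^{1-2\eps}$ with $C$ independent of $i$, which contradicts \eqref{eq:contra}.
\end{proof}

Finally, we reduce the elastic problem to the boundary, following Schumann \cite{Sch89}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
\textit{Step 1.} For $v\in H$, let $\mathsf Kv$ minimize the elastic energy among the fields $U$ with $U=0$ on $\Sigma_D$ and $U\cdot\nn=v$ on $\Sigma$. Define
\[
\langle Av,v'\rangle=\int_\Omega\mathsf Ce(\mathsf Kv):e(\mathsf Kv').
\]
This operator is bounded and symmetric. It is coercive by Korn's inequality and the trace theorem. Minimizing \eqref{eq:elastic} first with $U\cdot\nn$ fixed on $\Sigma$, we see that $(u,\mu)$ solves \eqref{eq:VI} with
\[
f=Ag-\mathsf K^*F.
\]

On $\Sigma$, the field $\mathsf Kv$ has prescribed normal displacement and zero tangential traction. These boundary conditions are elliptic, again by Korn's inequality. The standard parametrix construction \cite[Section 20.1]{Hor85} shows that $A$ is admissible, and that $(g,F)\mapsto f$ is continuous with values in $\mathcal F$.

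The symbol $a_1(x,\xi)$ is computed from the half-space problem with constant tensor $\mathsf C(x)$. For $\xi\ne0$ this is a coercive system of ordinary differential equations. So $a_1$ depends smoothly on the tensor, the normal and $\xi$. If $\mathsf C(x)$ is isotropic, rotation invariance makes $a_1$ a positive multiple of $|\xi|$.

Let $\mathcal U$ be the set of tensors whose symbol is $\delta$-isotropic for every unit normal. This set is open and contains the isotropic tensors. Corollary \ref{cor:regular} and \eqref{eq:deg} now give the last two assertions of the theorem. In particular, the data with $\Deg(u)=\emptyset$ form a Borel set.

\textit{Step 2.} We claim that in each of the three cases, the closure in $\mathcal F$ of the allowed perturbations of $f$ contains every $\psi\in C_c^\infty(\Sigma)$.

(a) The function $A^{-1}\psi\in H$ is smooth in $\Sigma$ by ellipticity. So it is a limit in $H\cap C^\infty_{\rm loc}(\Sigma)$ of functions $g_i\in C^\infty(\overline\Sigma)$, and $Ag_i\to\psi$ in $\mathcal F$.

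(b) Choose a smooth field $U'$ that vanishes on $\p\Omega$ and has traction $\psi\nn$ there. This amounts to prescribing $\p_\nn U'$. Put $F'=-\operatorname{div}(\mathsf Ce(U'))$. Since $U'$ is orthogonal in energy to every $\mathsf Kv$, integration by parts gives $-\mathsf K^*F'=\psi$.

(c) Let $T\in\mathcal F^*$ annihilate $\mathsf K^*F'$ for every $F'$ supported in the ball. The functional $T$ is the sum of an element of $H$ and a distribution with compact support in $\Sigma$. The Poisson operator $\mathsf K$ extends to such data. It gives a solution $\mathsf KT$ of the homogeneous system in $\Omega$, whose normal component has distributional boundary value $T$ on $\Sigma$.

By assumption, $\mathsf KT$ vanishes in the ball. Hence it vanishes in $\Omega$, by analyticity or by unique continuation for the isotropic Lam\'e system \cite{DR93}. So $T(\psi)=0$, and the claim follows from the Hahn--Banach theorem.

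\textit{Step 3.} In each case, choose an absolutely convergent series of perturbations with dense span. Multiply its terms by independent coefficients, uniformly distributed in $[-1,1]$. The law of the sum is a compactly supported probability measure. By Step 2 and Theorem \ref{thm:abstract}, it gives full measure to every translate of the set of data with $\Deg(u)=\emptyset$. This set is therefore prevalent.
\end{proof}

\end{document}
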